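\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\DeclareMathOperator{\Supp}{Supp}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Cl}{Cl}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Hom}{Hom}

\newtheorem{thm}[subsection]{Theorem}
\newtheorem{cor}[subsection]{Corollary}
\newtheorem{lem}[subsection]{Lemma}
\newtheorem{prop}[subsection]{Proposition}
\theoremstyle{definition}
\newtheorem{exa}[subsection]{Example}
\newtheorem{rem}[subsection]{Remark}

\newcommand{\PP}{\mathbb P}
\newcommand{\A}{\mathbb A}
\newcommand{\N}{\mathbb N}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\bir}{\dashrightarrow}
\newcommand{\gp}{\mathrm{gp}}

\title{Components of the fibres of a Fano fibration}
\author{Claude}
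\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $f\colon X\to Z$ be a Fano fibration of dimension $d$ over a curve. We prove that if $X$ has terminal singularities, then the number of irreducible components of a fibre of $f$ is bounded in terms of $d$. If $X$ is only $\epsilon$-lc, we show that this number is at most a constant times $(1+e)^{1-2/d}$, where $e$ counts the exceptional divisors over the fibre with log discrepancy at most one, and that the exponent is optimal. Both results come from a structure theorem: the vertical divisors with log discrepancy at most one are lattice points of a bounded number of cones, on each of which the log discrepancy is convex.
\end{abstract}

\maketitle

\section{Introduction}

The ground field $k$ is algebraically closed of characteristic zero. Let $f\colon X\to Z$ be a contraction onto a smooth curve such that $X$ is $\epsilon$-lc of dimension $d$ and $-K_X$ is ample over $Z$. The general fibres of $f$ form a bounded family \cite{B-BAB}, and one would like to know how far the singularities of $X$ control a special fibre
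$$
f^*z=m_1S_1+\dots+m_cS_c .
$$

The multiplicities $m_i$ are well understood. Mori and Prokhorov \cite{MP} bounded them for terminal del Pezzo fibrations. Birkar bounded them in every dimension, first when the log general fibres are bounded \cite{B-base} and then in general \cite{B-beyond}, by proving the conjectures of M$^{\rm c}$Kernan and Shokurov. Over bases of higher dimension, a lower bound for the lc threshold of a suitable Cartier divisor through a point was recently obtained in \cite{OAI}.

This paper is about the number $c$ of components. If $X$ is Gorenstein, every $S_i$ has a positive integral anti-canonical degree, so $c$ is at most the degree of a general fibre. If $X$ is smooth and $f^*z$ is reduced with simple normal crossings, Loginov \cite{Lo} showed that $c\le d$. Without a bound on the Cartier index there is no such argument. In \cite{B-base} a fibre is controlled through a lower bound on the log canonical volumes of its components, but anti-canonical volumes have no lower bound, and $c$ is unbounded already for canonical threefolds (Example \ref{ex-toric}). Our first result says that terminal singularities behave differently.

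\begin{thm}\label{t-terminal}
Let $d$ be a natural number. Then there is a natural number $C$ depending only on $d$ satisfying the following: let $f\colon X\to Z$ be a contraction onto a curve such that

$\bullet$ $X$ is terminal of dimension $d$, and

$\bullet$ $-K_X$ is ample over $Z$.

\noindent
Then every fibre of $f$ has at most $C$ irreducible components.
\end{thm}

We assume nothing about the Cartier index, the Picard number, or the singularities of the fibre. The fibres in the theorem do not form a bounded family: for $d=3$ they include the weighted projective planes attached to all the Markov triples \cite{HP}.

\begin{cor}\label{c-terminal}
Let $f\colon X\to Z$ be a contraction of normal varieties of relative dimension $n$, where $X$ is terminal and $-K_X$ is ample over $Z$.
\begin{enumerate}
\item The number of prime divisors on $X$ which map onto a given prime divisor on $Z$ is bounded in terms of $n$.
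\item If $Z$ is a curve, then for each closed point $z\in Z$ the rank of the class group of $X\times_Z\Spec\mathcal O_{Z,z}$ is bounded in terms of $n$. In particular, so is the relative Picard number of $f$ near $z$.
\end{enumerate}
\end{cor}

For worse singularities we can say exactly how fast $c$ may grow. Given a klt pair $(X,B)$ over $Z$, let $e(X,B,z)$ be the number of prime exceptional$/X$ divisors $E$ which map to $z$ and have log discrepancy $a(E,X,B)\le 1$. This number is finite, and it is zero if $(X,B)$ is terminal.

\begin{thm}\label{t-count}
Let $d\ge 2$ be a natural number and $\epsilon>0$ a real number. Then there is a real number $C$ depending only on $d,\epsilon$ satisfying the following: let $(X,B)$ be a pair, $f\colon X\to Z$ a contraction onto a curve, and $z\in Z$ a closed point such that

$\bullet$ $(X,B)$ is $\epsilon$-lc of dimension $d$,

$\bullet$ $-(K_X+B)$ is ample over $Z$, and

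$\bullet$ $B$ contains no component of $f^*z$.

\noindent
Then the number of irreducible components of $f^*z$ is at most
$$
C\,\bigl(1+e(X,B,z)\bigr)^{1-\frac2d}.
$$
For every $d$ the exponent $1-\frac2d$ is optimal, even for $B=0$ and $X$ canonical.
\end{thm}

The coefficients of $B$ are arbitrary rational numbers here. For toric fibrations the theorem is a statement about the vertices of a lattice polytope. The next theorem explains why the same count is valid in general. See \ref{s-toroidal} for the terminology.

\begin{thm}\label{t-cones}
Let $d,q$ be natural numbers and $\epsilon>0$ a real number. Then there is a natural number $N$ depending only on $d,q,\epsilon$ satisfying the following: let $(X,B)$ be a pair, $f\colon X\to Z$ a contraction onto a curve, and $z\in Z$ a closed point such that

$\bullet$ $(X,B)$ is $\epsilon$-lc of dimension $d$ and $qB$ is integral,

$\bullet$ $X$ is of Fano type over $Z$, and

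$\bullet$ $-(K_X+B)$ is nef over $Z$.

\noindent
Then, after shrinking $Z$ around $z$, there is a toroidal pair $(W,D)$, proper over $Z$ and birational to $X$ over $Z$, such that
\begin{enumerate}
\item the fibre of $W$ over $z$ is a union of at most $N$ strata,
\item every prime divisor $E$ over $X$ which maps to $z$ and has $a(E,X,B)\le 1$ is given by a lattice point in the cone of one of these strata, and
\item the log discrepancy with respect to $(X,B)$ is a convex function on each of these cones.
\end{enumerate}
\end{thm}

Here is the idea of the proofs. Birkar's theorems give a bounded lc complement which contains every component of $f^*z$. Its generic log fibre is bounded, so it is birationally pulled back from one of finitely many toroidal families. The cones of the pulled back family can be arbitrarily long, but their number is bounded. The model $W$ need not map to $X$, and we make no attempt to compare the two by a bounded sequence of steps. Instead we observe that the log discrepancy of any Calabi--Yau boundary on $X$ is convex on the cones of $W$. Now suppose that $X$ is terminal and that the fibre has many components. Two of them lie in the same cone and are congruent modulo $2$. Their midpoint is a divisor with log discrepancy at most one, which cannot be exceptional. It cannot be a component of the fibre either, because $-K_X$ is ample.

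Relatively bounded toroidal models were used for Fano fibrations by Birkar \cite{B-beyond} and by Birkar and Qu \cite{BQ}, and Section 3 follows that idea. The parity argument goes back to Doignon \cite{Do}, and the exponent in Theorem \ref{t-count} comes from a theorem of Andrews \cite{An}.

We should also say what is not proved here. The main open problem in this circle of ideas is Shokurov's conjecture that an $\epsilon$-lc Fano fibration has bounded $\epsilon$-lc complements, together with the related ACC conjecture for minimal log discrepancies. We do not settle either of them, even over curves; see Remark \ref{rem-open}.

\section{Preliminaries}

\subsection{Pairs}
A \emph{contraction} is a projective morphism $f\colon X\to Z$ of normal quasi-projective varieties with $f_*\mathcal O_X=\mathcal O_Z$. A \emph{pair} $(X,B)$ consists of a normal variety and a $\Q$-divisor $B\ge 0$ with $K_X+B$ $\Q$-Cartier. We write $a(E,X,B)$ for the log discrepancy of a prime divisor $E$ over $X$, and we use the same notation when $B$ is not effective. The pair is \emph{$\epsilon$-lc} if all its log discrepancies are $\ge\epsilon$. For the standard terminology we refer to \cite{KM}.

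When $Z$ is a curve with a chosen closed point $z$, we always take $Z$ to be affine, and we shrink it around $z$ whenever convenient.

\subsection{Fano type varieties}\label{s-FT}
We say $X$ is \emph{of Fano type} over $Z$ if there is a klt pair $(X,\Delta)$ with $-(K_X+\Delta)$ ample over $Z$. By \cite{BCHM}, on a small $\Q$-factorialisation of such an $X$ we can run an MMP over $Z$ on any $\Q$-divisor, and the MMP terminates and preserves the Fano type property. Section rings of $\Q$-divisors are finitely generated over $Z$, and nef$/Z$ $\Q$-Cartier divisors are semi-ample over $Z$.

In particular, suppose $(X,B)$ is $\epsilon$-lc with $\epsilon\le\frac12$ and $-(K_X+B)$ is nef over $Z$. Adding a general member of a free multiple of $-(K_X+B)$, we get $\Gamma\ge B$ such that $(X,\Gamma)$ is $\epsilon$-lc and $K_X+\Gamma\sim_\Q0/Z$.

\subsection{Boundedness results}\label{s-bnd}
We use the following three theorems of Birkar.

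(1) \cite[Theorem 1.1]{B-BAB} The $\epsilon$-lc Fano varieties of fixed dimension form a bounded family.

(2) \cite[Theorem 1.8]{B-compl} Given $d,p\in\N$ there is $n\in\N$ with the following property. Let $(X,\Theta)$ be lc of dimension $d$ with $p\Theta$ integral. Let $X\to Z$ be a contraction with $\dim Z>0$ such that $X$ is of Fano type over $Z$ and $-(K_X+\Theta)$ is nef over $Z$. Then over a neighbourhood of any point of $Z$ there is $\Lambda\ge\Theta$ with $(X,\Lambda)$ lc and $n(K_X+\Lambda)\sim0$.

(3) \cite[Theorem 1.1]{B-beyond} Given $d\in\N$ and $\epsilon>0$ there is $\delta>0$ with the following property. Let $(X,\Gamma)$ be $\epsilon$-lc of dimension $d$ and $f\colon X\to Z$ a contraction onto a curve, with $K_X+\Gamma\sim_\Q0/Z$ and $-K_X$ big over $Z$. Then $(X,\Gamma+\delta f^*z)$ is lc for every closed point $z\in Z$.

\subsection{Toroidal pairs}\label{s-toroidal}
A \emph{toroidal pair} $(W,D)$ is a strict toroidal embedding $W\setminus D\subset W$ with its reduced boundary. Equivalently, $W$ is a variety with a Zariski fine and saturated log structure which is log smooth over $k$ and is trivial exactly on $W\setminus D$ \cite{Ka-log,Ka-toric}. Then $(W,D)$ is lc and $K_W+D$ is Cartier. The \emph{strata} are the connected components of the loci on which the characteristic monoid has constant rank.

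Let $\xi$ be the generic point of a stratum and $P$ its characteristic monoid. The \emph{cone} of the stratum is $\sigma=\Hom(P,\R_{\ge0})$, with the lattice $\Hom(P^{\gp},\Z)$. Its dimension is at most $\dim W$. We have $\widehat{\mathcal O}_{W,\xi}\simeq k(\xi)[[P]]$, and each $u\in\sigma$ defines a valuation
$$
v_u\Bigl(\sum c_p\chi^p\Bigr)=\min\{\langle u,p\rangle \mid c_p\neq0\}.
$$
For a fixed non-zero $g\in\mathcal O_{W,\xi}$ only finitely many exponents matter, so $u\mapsto v_u(g)$ is a minimum of finitely many linear functions. In particular it is concave.

A primitive lattice point $u\in\sigma$ gives a prime divisor $E_u$ over $W$ with $v_u=\ord_{E_u}$, and distinct primitive points of $\sigma$ give distinct divisors. As the stratum varies, the divisors $E_u$ are exactly the lc places of $(W,D)$. If $(X,B)$ is a pair birational to $W$, we put
$$
a(ru,X,B):=r\,a(E_u,X,B)\qquad (r\in\Q_{\ge0}).
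$$
We say that the log discrepancy is \emph{convex} on $\sigma$ if this function extends to a convex function on $\sigma$.

\subsection{Lattice polytopes}
We need two classical facts about lattice polytopes $\Pi\subset\R^n$ of dimension $n$. The first is the theorem of Andrews \cite{An}: the number of vertices of $\Pi$ is at most a constant, depending on $n$, times $\vol(\Pi)^{\frac{n-1}{n+1}}$. The second is the flatness theorem (see \cite{KL}): there is a number $w_n$ such that every convex body in $\R^n$ of lattice width greater than $w_n$ contains a lattice point.

\begin{lem}\label{l-vertices}
For each $n\ge1$ there is a real number $C_n$ such that a lattice polytope of dimension at most $n$ with $L$ lattice points has at most $C_nL^{\frac{n-1}{n+1}}$ vertices.
\end{lem}
\begin{proof}
We use induction on $n$, the case $n=1$ being clear. The exponent increases with $n$, so we may assume that the polytope $\Pi\subset\R^n$ has dimension $n$.

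If the lattice width of $\Pi$ is at most $2w_n$, then its vertices lie on at most $2w_n+1$ parallel lattice hyperplanes. We apply induction to the convex hull of the vertices on each hyperplane.

Otherwise, every translate of $Q=\frac12\Pi$ contains a lattice point, that is, $Q+\Z^n=\R^n$. So $Q$ contains a measurable fundamental domain $Q_0$ for $\Z^n$. Each $x\in Q$ can be written as $y-x_0$ with $y\in\Z^n$ and $x_0\in Q_0$, and then $y=x+x_0\in\Pi$. Thus $Q$ is covered by $L$ translates of $-Q_0$, hence $\vol(\Pi)\le2^nL$. Now apply the theorem of Andrews.
\end{proof}

\section{Toroidal models with boundedly many strata}

We first construct the model from the generic fibre alone.

\begin{prop}\label{p-model}
Let $r$ be a natural number. Then there is a natural number $N$ depending only on $r$ satisfying the following. Let $Z$ be a smooth curve with function field $K$ and $z\in Z$ a closed point. Let $F\subset\PP^r_K$ be a geometrically integral projective variety and $G\subset F$ a reduced divisor, both of degree at most $r$. Then, after shrinking $Z$ around $z$, there exist a toroidal pair $(W,D)$, a proper morphism $W\to Z$, and a birational morphism $W_K\to F$ such that
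\begin{enumerate}
\item the fibre of $W$ over $z$ is contained in $D$ and is a union of at most $N$ strata, and
\item $(W\setminus D)_K$ maps isomorphically onto an open subset of $F\setminus G$.
\end{enumerate}
\end{prop}
\begin{proof}
\emph{Step 1.} We reduce to finitely many toroidal families. There are only finitely many possible Hilbert polynomials for $F$ and $G$. So there are finitely many integral varieties $T^\circ$, each carrying a flat projective family $\mathcal F\to T^\circ$ with geometrically integral fibres and a closed subscheme $\mathcal G\subset \mathcal F$ containing no fibre, such that each $(F,G)$ is the fibre over a $K$-point of some $T^\circ$.

Compactify one of these families. By \cite[Theorem 2.1]{AK} and \cite[Theorem 1.1]{ADK}, it has a birational modification which is a toroidal morphism
$$
\pi\colon(V,D_V)\to(T,D_T)
$$
of projective toroidal pairs, such that $V\setminus D_V$ maps isomorphically onto an open subset which is disjoint from $\mathcal G$. After toroidal modifications of $V$ and $T$, we may assume that $\pi$ maps each cone onto a cone \cite[Proposition 4.4]{AK}. Then, for each $x\in V$, the map of characteristic monoids $Q\to P$ at $\pi(x)$ and $x$ induces an injection $Q^{\gp}\to P^{\gp}$.

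Shrink $T^\circ$ so that it is an open subset of $T\setminus D_T$ and so that, for every point $t\in T^\circ$, the fibre $V_t$ is geometrically integral and maps birationally to $\mathcal F_t$. The part of $T^\circ$ that we removed is treated by Noetherian induction. We end up with finitely many morphisms $\pi$, and we may fix one of them.

Two numbers depend only on $\pi$. Let $N_1$ be an upper bound, over all closed points $t\in T$, for the total number of connected components of the sets $O\cap V_t$, where $O$ runs through the strata of $V$. Let $N_2$ be an upper bound for the orders of the torsion subgroups of the finitely many groups $P^{\gp}/Q^{\gp}$.

\emph{Step 2.} We construct $W$. The $K$-point of $T^\circ$ given by $(F,G)$ extends to a morphism $\phi\colon Z\to T$. We may assume that $\phi(Z\setminus\{z\})\subset T^\circ$. Give $Z$ the log structure defined by $z$. Then $\phi$ is a morphism of log schemes. Let $W$ be the fibre product of $V$ and $Z$ over $T$ in the category of fine and saturated log schemes.

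The scheme $W$ is finite over the usual fibre product and agrees with it over $Z\setminus\{z\}$. So it is proper over $Z$. Since $\pi$ is log smooth, $W$ is log smooth over $Z$, hence over $k$. In particular $W$ is normal, and the locus where its log structure is trivial is dense. This locus is
$$
(V\setminus D_V)\times_T(Z\setminus\{z\}),
$$
which is smooth over $Z\setminus\{z\}$ with irreducible generic fibre. So $W$ is a variety, and $(W,D)$ is a toroidal pair, where $D$ is the complement of that locus. Property (2) holds by construction. The fibre over $z$ is a union of components of $D$, hence a union of strata.

\emph{Step 3.} We count these strata. Put $t=\phi(z)$ and let $Y$ be a connected component of $O\cap V_t$ for some stratum $O$. Let $Q\to P$ be the map of characteristic monoids along $Y$, and write $A_P=\Spec k[P]$ and $A_Q=\Spec k[Q]$.

Since $Q^{\gp}\to P^{\gp}$ is injective and the characteristic is zero, \'etale locally near a point of $Y$ there is a chart giving a smooth strict morphism
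$$
V\to T\times_{A_Q}A_P .
$$
In this chart $Y$ is the fibre over $t$ and the vertex of $A_P$. Let $s$ be a local parameter at $z$. The morphism $Z\to A_Q$ sends $\chi^m$ to a unit times $s^{w(m)}$, for some homomorphism $w\colon Q\to\N$. \'Etale locally on $Z$ the units extend to a homomorphism on $P^{\gp}$, so they can be absorbed by translating $A_P$. Therefore $W$ is locally smooth and strict over
$$
Z\times_{\A^1}\Spec k[P'],
$$
where $P'$ is the saturated pushout of $P\leftarrow Q\to\N$.

The injectivity of $Q^{\gp}\to P^{\gp}$ gives an exact sequence
$$
0\to\Z\to P'^{\gp}\to P^{\gp}/Q^{\gp}\to0 .
$$
So the torsion subgroup $H$ of $P'^{\gp}$ has order at most $N_2$, independently of $w$. Every element of $P'$ has a positive multiple in the image of $P\oplus\N$. Hence, at a point of $\Spec k[P']$ lying over the vertex of $A_P$ and over $s=0$, the function $\chi^{p}$ vanishes for every $p\in P'\setminus H$. There are at most $|H|$ such points, and they have the same characteristic monoid.

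It follows that the reduced preimage of $Y$ in the fibre of $W$ over $z$ is finite and \'etale over $Y$ of degree at most $N_2$, and that each of its connected components lies in a single stratum. These preimages cover the fibre. So the fibre consists of at most $N:=N_1N_2$ strata.
\end{proof}

Next we find a boundary which detects the divisors we want to count.

\begin{lem}\label{l-compl}
Let $d,q$ be natural numbers and $\epsilon>0$ a real number. Then there are natural numbers $l,n$ depending only on $d,q,\epsilon$ satisfying the following. Let $(X,B)$ be an $\epsilon$-lc pair of dimension $d$ and $f\colon X\to Z$ a contraction onto a curve such that $X$ is of Fano type over $Z$ and $-(K_X+B)$ is nef over $Z$. Let $0\le B_0\le B$ with $qB_0$ integral, and let $z\in Z$ be a closed point. Then, after shrinking $Z$, there is $\Lambda\ge B_0+\frac1lf^*z$ such that $(X,\Lambda)$ is lc and $n(K_X+\Lambda)\sim0$.
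\end{lem}
\begin{proof}
We may assume $\epsilon\le\frac12$. Replacing $X$ with a small $\Q$-factorialisation, we may assume that $X$ is $\Q$-factorial. Pick $\Gamma\ge B$ as in \ref{s-FT}. By \ref{s-bnd}(3), there is $l$ depending only on $d,\epsilon$ such that $(X,\Gamma+\frac1lf^*z)$ is lc. Put $\Theta=B_0+\frac1lf^*z$. Then $ql\Theta$ is integral and
$$
-(K_X+\Theta)\sim_\Q\Gamma-B_0\ge0/Z .
$$

Run an MMP over $Z$ on $-(K_X+\Theta)$. It ends with a model $X'$, of Fano type over $Z$, on which $-(K_{X'}+\Theta')$ is nef over $Z$. The MMP is crepant for $\Gamma+\frac1lf^*z\ge\Theta$, so $(X',\Theta')$ is lc. By \ref{s-bnd}(2) there is $\Lambda'\ge\Theta'$ with $(X',\Lambda')$ lc and $n(K_{X'}+\Lambda')\sim0$, where $n$ depends only on $d$ and $ql$.

Let $K_X+\Lambda$ be the crepant pullback of $K_{X'}+\Lambda'$. On a common resolution, the pullback of $K_X+\Theta$ is at most the pullback of $K_{X'}+\Theta'$, by the negativity lemma. Hence $\Lambda\ge\Theta$.
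\end{proof}

\begin{prop}\label{p-adapted}
In the setting of Lemma \ref{l-compl}, there is a natural number $N$ depending only on $d,q,\epsilon$ and, after shrinking $Z$, a toroidal pair $(W,D)$, proper over $Z$ and birational to $X$ over $Z$, such that
\begin{enumerate}
\item the fibre $W_z$ is contained in $D$ and is a union of at most $N$ strata,
\item every prime divisor on $W$ which meets $W_z$ and is not a component of $D$ is also a divisor on $X$, and
\item every prime divisor $E$ over $X$ which maps to $z$ and has $a(E,X,\Lambda)<1$ is of the form $E_u$, where $u$ lies in the cone of a stratum contained in $W_z$.
\end{enumerate}
\end{prop}
\begin{proof}
We may assume $d\ge2$ and $\epsilon\le\frac12$. Let $K=k(Z)$ and let $X_K$ be the generic fibre. Put
$$
F=\Proj\bigoplus_{m\ge0}H^0(X_K,-mK_{X_K}).
$$
Since $X_K$ is of Fano type, $X_K\bir F$ is a birational map whose inverse contracts no divisors, and $-K_F$ is ample. If $\Gamma$ is as in \ref{s-FT} and $\Gamma_F$ is its pushdown, then $(F,\Gamma_F)$ is crepant to $(X_K,\Gamma_K)$. So $F$ is $\epsilon$-lc. The same holds over the algebraic closure of $K$.

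By \ref{s-bnd}(1), a bounded multiple of $-K_F$ is very ample, with bounded degree and with a bounded number of sections. This gives an embedding of $F$ which is defined over $K$. The pushdown $\Lambda_F$ of $\Lambda$ satisfies $n\Lambda_F\sim-nK_F$, so $G:=\Supp\Lambda_F$ has bounded degree too. Let $(W,D)$ be given by Proposition \ref{p-model} for $F,G$. Then (1) holds.

Let $R$ be a prime divisor on $W$ which meets $W_z$ and is not a component of $D$. Since $W_z\subset D$, the divisor $R$ dominates $Z$. By \ref{p-model}(2) it is a divisor on $F$ which is not contained in $G$. So it is a divisor on $X$, and it is not a component of $\Lambda$. This proves (2).

Let $K_W+\Lambda_W$ be the crepant transform of $K_X+\Lambda$. By the last paragraph, $\Lambda_W$ is supported on $D$ near $W_z$. Its coefficients are at most $1$ because $(X,\Lambda)$ is lc. Thus $\Lambda_W\le D$ near $W_z$. If $E$ is as in (3), we get
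$$
0\le a(E,W,D)\le a(E,W,\Lambda_W)=a(E,X,\Lambda)<1 .
$$
As $K_W+D$ is Cartier, $a(E,W,D)$ is an integer, so it is zero. Hence $E$ is an lc place of $(W,D)$. Its centre is the closure of a stratum contained in $W_z$, and $E$ is given by a lattice point of the cone of that stratum.
\end{proof}

\section{Convexity of log discrepancies}

The model $W$ was built from a single boundary $\Lambda$. The point of this section is that it controls all the other Calabi--Yau boundaries as well, however large their degree and however bad their singularities.

\begin{prop}\label{p-convex}
Let $X\to Z$ be a contraction onto a curve and $z\in Z$ a closed point. Let $(W,D)$ be a toroidal pair, proper over $Z$ and birational to $X$ over $Z$, which satisfies \ref{p-adapted}(2). Let $\sigma$ be the cone of a stratum contained in $W_z$.
\begin{enumerate}
\item If $\Gamma\ge0$ is any $\Q$-divisor on $X$ with $K_X+\Gamma\sim_\Q0/Z$, then $a(\,\cdot\,,X,\Gamma)$ is convex on $\sigma$.
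\item If $(X,B)$ is a pair with $-(K_X+B)$ semi-ample over $Z$, then $a(\,\cdot\,,X,B)$ is convex on $\sigma$.
\end{enumerate}
\end{prop}
\begin{proof}
(1) Choose $K_X$ and $K_W$ using the same rational top form. After shrinking $Z$, we have $m(K_X+\Gamma)=\Div_X(h)$ for some $m\in\N$ and some rational function $h$. Define $\Gamma_W$ by $m(K_W+\Gamma_W)=\Div_W(h)$. Then $(X,\Gamma)$ and $(W,\Gamma_W)$ have the same log discrepancies.

The divisor $m(\Gamma_W-D)$ is Cartier because $K_W+D$ is. Let $g$ be a local equation for it at the generic point $\xi$ of the stratum. Since $a(E_u,W,D)=0$ for every primitive lattice point $u\in\sigma$, we get
$$
a(u,X,\Gamma)=-\tfrac1m\,v_u(g)
$$
for every rational point $u\in\sigma$.

A prime divisor through $\xi$ which is not in $D$ is a divisor on $X$, so its coefficient in $\Gamma_W$ is non-negative. Thus $g$ has poles only along $D$ near $\xi$. If $p$ is a sufficiently large multiple of an interior element of the characteristic monoid, then $g':=\chi^pg$ belongs to $\mathcal O_{W,\xi}$. Therefore
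$$
m\,a(u,X,\Gamma)=\langle u,p\rangle-v_u(g').
$$
This is a linear function minus a concave function, so it is convex.

(2) Pick $m$ so that $-m(K_X+B)$ is Cartier and generated by sections $s_1,\dots,s_j$. Put $\Gamma_i=B+\frac1m\Div(s_i)$. For every prime divisor $E$ over $X$, some $s_i$ does not vanish along the centre of $E$. So
$$
a(E,X,B)=\max_i\,a(E,X,\Gamma_i),
$$
and a maximum of convex functions is convex.
\end{proof}

When $-(K_X+B)$ is ample, we can also separate the components of the fibre from one another.

\begin{lem}\label{l-extreme}
In the setting of Proposition \ref{p-convex}, let $(X,B)$ be a pair such that $-(K_X+B)$ is ample over $Z$ and $B$ contains no component of $f^*z$, where $f$ is the morphism $X\to Z$. Let $\mathcal V$ be a set of primitive lattice points $u\in\sigma$ for which $E_u$ is a component of $f^*z$, and let $\Pi$ be its convex hull. Then
\begin{enumerate}
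\item every element of $\mathcal V$ is a vertex of $\Pi$, and
\item every lattice point of $\Pi$ which is not a vertex is a positive multiple of a primitive point $u'$ such that $E_{u'}$ is exceptional over $X$, maps to $z$, and has $a(E_{u'},X,B)\le1$.
\end{enumerate}
\end{lem}
\begin{proof}
The set $\mathcal V$ is finite. Let $u$ be a lattice point of $\Pi$ which is not a vertex. Write
$$
u=\sum\lambda_ju_j,\qquad \lambda_j>0,\qquad\sum\lambda_j=1,
$$
where the $u_j\in\mathcal V$ are vertices of $\Pi$, hence different from $u$. Write $u=ru'$ with $r\in\N$ and $u'$ primitive. A local parameter at $z$ is a monomial on $W$ up to a unit, so its value is a linear function on $\sigma$. It is positive at each $u_j$. Thus $u\ne 0$ and $E_{u'}$ maps to $z$.

We have $a(u_j,X,B)=1$ for every $j$. So \ref{p-convex}(2) gives
$$
r\,a(E_{u'},X,B)=a(u,X,B)\le1 .
$$

Suppose that $E_{u'}$ is a divisor on $X$. Then it is a component of $f^*z$ and has log discrepancy $1$, so $r=1$ and $u=u'$. Since $-(K_X+B)$ is ample over $Z$, there is
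$$
0\le M\sim_\Q-(K_X+B)/Z
$$
which contains $E_{u_1}$ but does not contain $E_u$. Applying \ref{p-convex}(1) to $\Gamma=B+M$, we get
$$
1=a(u,X,\Gamma)\le\sum\lambda_j\,a(u_j,X,\Gamma)<1,
$$
a contradiction. So $E_{u'}$ is exceptional over $X$. This proves (2). It also shows that $u\notin\mathcal V$, which proves (1).
\end{proof}

\section{Proof of the main results}

\begin{proof}[Proof of Theorem \ref{t-cones}]
Apply Lemma \ref{l-compl} and Proposition \ref{p-adapted} with $B_0=B$. If $E$ maps to $z$ and $a(E,X,B)\le1$, then
$$
a(E,X,\Lambda)\le a(E,X,B)-\tfrac1l\ord_E(f^*z)<1 .
$$
So (1) and (2) follow from Proposition \ref{p-adapted}. Since $-(K_X+B)$ is semi-ample over $Z$, (3) follows from Proposition \ref{p-convex}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t-count}]
\emph{Step 1.} The variety $X$ is of Fano type over $Z$. Apply Lemma \ref{l-compl} and Proposition \ref{p-adapted} with $B_0=0$ and $q=1$. The resulting numbers $l,N$ depend only on $d,\epsilon$.

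Let $S$ be a component of $f^*z$. Since $\Lambda\ge\frac1lf^*z$ and $(X,\Lambda)$ is lc, the multiplicity of $S$ in $f^*z$ is at most $l$, and $a(S,X,\Lambda)<1$. So $S$ is given by a primitive lattice point in one of at most $N$ cones.

Fix one such cone $\sigma$ and an integer $1\le\mu\le l$. Let $\mathcal V$ be the set of primitive lattice points of $\sigma$ which give components of $f^*z$ of multiplicity $\mu$. As there are at most $Nl$ choices of $(\sigma,\mu)$, it is enough to bound $|\mathcal V|$.

\emph{Step 2.} Let $\Pi$ be the convex hull of $\mathcal V$. It lies in the affine hyperplane on which a local parameter at $z$ has value $\mu$. So $\dim\Pi\le d-1$, and distinct lattice points of $\Pi$ span distinct rays.

Put $e=e(X,B,z)$. By Lemma \ref{l-extreme}, the set of vertices of $\Pi$ is $\mathcal V$, and $\Pi$ has at most $e$ other lattice points. Lemma \ref{l-vertices} with $n=d-1$ gives
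$$
|\mathcal V|\le C_{d-1}\,(|\mathcal V|+e)^{1-\frac2d}.
$$
If $|\mathcal V|\le e$, the right hand side is at most $2C_{d-1}\,e^{1-\frac2d}$. If $|\mathcal V|>e$, we get $|\mathcal V|^{\frac2d}\le2C_{d-1}$. In either case $|\mathcal V|$ is at most a constant depending on $d$ times $(1+e)^{1-\frac2d}$.

The optimality of the exponent is shown in Example \ref{ex-toric}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t-terminal}]
We may assume $d\ge2$. The theorem is then the case $B=0$ and $e(X,0,z)=0$ of Theorem \ref{t-count}.

In this case Lemma \ref{l-vertices} is not needed. By Lemma \ref{l-extreme}, the polytope $\Pi$ of the last proof has no lattice points other than its vertices. So no two elements of $\mathcal V$ are congruent modulo $2$ in the affine lattice containing $\Pi$. Hence $|\mathcal V|\le2^{d-1}$, and we can take $C=2^{d-1}Nl$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{c-terminal}]
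(1) Let $R$ be a prime divisor on $Z$. Let $Z'\subset Z$ be a curve cut out by general hyperplane sections, put $X'=f^{-1}Z'$, and pick $z\in Z'\cap R$. Then $X'\to Z'$ is a contraction, $X'$ is terminal of dimension $n+1$, and $-K_{X'}$ is ample over $Z'$. Since $z$ is a general point of $R$, each prime divisor on $X$ which maps onto $R$ contains a component of the fibre over $z$, and distinct divisors contain distinct components. Now apply Theorem \ref{t-terminal}.

(2) Let $c$ be the number of components of $f^*z$ and let $X_K$ be the generic fibre. There is an exact sequence
$$
\Z^c\to\Cl(X\times_Z\Spec\mathcal O_{Z,z})\to\Cl(X_K)\to0 .
$$
The rank of $\Cl(X_K)$ is at most the rank of the class group of the geometric generic fibre. That fibre is a terminal Fano variety, so it has a resolution in a bounded family by \ref{s-bnd}(1), and the Picard group of the resolution has bounded rank. The number $c$ is bounded by Theorem \ref{t-terminal}.
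\end{proof}

\begin{exa}\label{ex-toric}
Put $n=d-1$ and let $\Pi\subset\R^n$ be a lattice polytope of dimension $n$. Let $Q\subset\R^n\times\R$ be the convex hull of $\Pi\times\{1\}$ and the points $(\pm e_i,0)$, where $e_1,\dots,e_n$ is the standard basis. The cones over the faces of $Q$ which do not contain the origin form a fan supported on the upper half space. This fan defines a toric contraction $f\colon X\to\A^1$ with general fibre $(\PP^1)^n$, and $-K_X$ is ample over $\A^1$.

The log discrepancy function is equal to $1$ on those faces, and every non-zero lattice point of $Q$ lies on one of them. So $X$ is canonical. The components of $f^*0$ correspond to the vertices of $\Pi$. The divisors counted by $e(X,0,0)$ correspond to the other lattice points of $\Pi$.

Assume $n\ge2$ and let $\Pi$ be the convex hull of the lattice points in a ball of large radius $\rho$ centred at the origin. It has about $\rho^n$ lattice points. By B\'ar\'any and Larman \cite{BL}, its number of vertices has order $\rho^{n\frac{n-1}{n+1}}$. Since $\frac{n-1}{n+1}=1-\frac2d$, the exponent in Theorem \ref{t-count} cannot be lowered. For $d=2$ the exponent is zero, and it cannot be lowered either because $e(X,0,0)$ is unbounded as $\Pi$ runs through longer and longer intervals.

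If instead $\Pi=[0,1]^n$, then $X$ is terminal. So the constant in Theorem \ref{t-terminal} is at least $2^{d-1}$, in contrast with the bound $d$ for semistable degenerations \cite{Lo}.
\end{exa}

\begin{rem}
In Theorem \ref{t-count} we cannot replace ample with nef, and we cannot allow $B$ to contain components of the fibre. Let $X$ be the minimal resolution of the conic bundle $xy=t^mw^2$ in $\PP^2\times\A^1$. Then $X$ is smooth, $-K_X$ is nef over $\A^1$, and the fibre over $t=0$ is a chain of curves $S_0,\dots,S_m$. Moreover, if
$$
B=\eta\sum_{i=0}^m i(m-i)S_i
$$
with $\eta>0$ sufficiently small, then $(X,B)$ is terminal and $-(K_X+B)$ is ample over $\A^1$.
\end{rem}

\begin{rem}\label{rem-open}
Our constants are not explicit, as they depend on the toroidalisation of a Hilbert scheme. The method also needs the base to be a curve near the point in question. We do not know whether the number of prime divisors over a closed point is bounded for terminal Fano contractions with a base of higher dimension.

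Theorem \ref{t-cones} turns the $\epsilon$-lc condition along a fibre into a condition on the values of convex functions at lattice points. This suggests an approach to $\epsilon$-lc complements over curves. What is missing is a way to pass between different cones, and to replace a convex function with small slopes by one that comes from an anti-pluricanonical divisor of bounded degree.
\end{rem}

\end{document}
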